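\documentclass[11pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[a4paper,textwidth=150mm,textheight=245mm,centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\sh}{\operatorname{sh}}

\allowdisplaybreaks

\begin{document}

\title{The sum of sizes of overlapping families\\
and the Erd\H{o}s matching conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Families $\mathcal A_1,\ldots,\mathcal A_m\subseteq\binom{[n]}k$ are
$s$-overlapping if one cannot choose $s+1$ pairwise disjoint sets from
$s+1$ different families. For $s=1$ this means that they are
cross-intersecting.

For all $k\ge3$, $m>s\ge1$ and $n\ge(k-1)(s/\ln2+2)+s+1$, we show that
such families satisfy
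\[
\sum_{i=1}^m|\mathcal A_i|
\le\max\left\{s\binom nk,\ m\left(\binom nk-\binom{n-s}k\right)\right\},
\]
and we find the extremal tuples. This extends Hilton's theorem and
confirms a conjecture of Frankl and Wang in this range. It includes the
Erd\H{o}s matching conjecture for $n\ge(1.443s+2)k$, with no assumption
on the size of $s$. This improves Frankl's range $n\ge(2s+1)k-s$, and
also the range $n\ge\frac53sk-\frac23s$ obtained by Frankl and Kupavskii
for large $s$. We further prove the rainbow matching conjecture for
$n\ge(2.1s+3)k$, and for $n\ge(1/\ln2+\varepsilon)sk+s$ when
$s\ge s_0(\varepsilon)$, and we give a sharp bound for the sum of
sufficiently many nontrivial overlapping families. The proofs merge an
overlapping tuple into one family of bounded matching number, which
allows an induction on $k$ alternating between the sum problem and the
one-family problem.
\end{abstract}

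\section{Introduction}

Throughout, $\binom{[n]}k$ is the collection of $k$-subsets of
$[n]=\{1,\ldots,n\}$, and $[a,b]=\{a,\ldots,b\}$. The \emph{matching
number} $\nu(\mathcal F)$ of a family is the largest number of pairwise
disjoint members. Its \emph{covering number} $\tau(\mathcal F)$ is the
least size of a set meeting all members. A \emph{rainbow matching} in
$\mathcal A_1,\ldots,\mathcal A_m$ consists of pairwise disjoint sets
taken from families with distinct indices. The families are
\emph{$s$-overlapping} if they have no rainbow matching of size $s+1$.
Our subject is the largest total size of an $s$-overlapping tuple.

The case $s=1$ concerns intersecting and cross-intersecting families.
There the answers are classical.

\begin{thm}[Erd\H{o}s--Ko--Rado \cite{EKR}]\label{ekr}
If $n>2k$ and $\mathcal F\subseteq\binom{[n]}k$ is intersecting, then
$|\mathcal F|\le\binom{n-1}{k-1}$. Equality holds only for the family of
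all $k$-sets through one point.
\end{thm}

\begin{thm}[Hilton \cite{hilton}]\label{hil}
If $n\ge2k$ and $\mathcal A_1,\ldots,\mathcal A_m\subseteq\binom{[n]}k$
are cross-intersecting, then
\[
\sum_{i=1}^m|\mathcal A_i|\le\max\left\{\binom nk,\ m\binom{n-1}{k-1}\right\}.
\]
\end{thm}

Both problems have also been solved for nontrivial families, that is,
under the condition $\tau>1$. Hilton and Milner \cite{hm} treated one
intersecting family, and Frankl \cite{fr24} the sum of two
cross-intersecting families. Zhang \cite{zhang26} recently treated
$m\ge3$ families. He showed that the maximum comes either from $m$ copies
of a largest nontrivial intersecting family, or from one large family and
$m-1$ copies of a three-member family.

For $s\ge2$, even the analogues of Theorems~\ref{ekr} and~\ref{hil} are
conjectures. For $S\in\binom{[n]}s$, put
\[
\mathcal E(S)=\left\{F\in\binom{[n]}k:F\cap S\ne\emptyset\right\},
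\qquad e(n,k,s)=|\mathcal E(S)|=\binom nk-\binom{n-s}k.
\]
Let $\ex(n,k,s)$ be the largest size of a family
$\mathcal F\subseteq\binom{[n]}k$ with $\nu(\mathcal F)\le s$.

\begin{conj}[Erd\H{o}s \cite{erdos65}]\label{emc}
If $n\ge(s+1)k$, then
\[
\ex(n,k,s)=\max\left\{\binom{(s+1)k-1}k,\ e(n,k,s)\right\}.
\]
\end{conj}

This is known for $k=2$ \cite{EG}, for $k=3$ \cite{fr17,LM}, and for $n$
very close to $(s+1)k$ \cite{fr17b}. In the range where the second term
dominates, the following bounds hold for general $k$.

\begin{thm}\label{known}
We have $\ex(n,k,s)=e(n,k,s)$ in each of the following cases.
\begin{enumerate}
\item[\textup{(i)}] \textup{(Frankl \cite{fr13})} $n\ge(2s+1)k-s$.
\item[\textup{(ii)}] \textup{(Frankl--Kupavskii \cite{FK22})}
$n\ge\frac53sk-\frac23s$, and $s$ exceeds an absolute constant.
\end{enumerate}
\end{thm}

When $s$ is large in terms of $k$, the problem can also be approached
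through its fractional version; see \cite{AFHRRS}. Here we are interested
in bounds that are uniform in $k$.

Frankl and Wang proposed a common extension of Theorem~\ref{hil} and
Conjecture~\ref{emc}.

\begin{conj}[Frankl--Wang \cite{FW}]\label{fw}
Let $m>s$ and $n\ge(s+1)k$. If
$\mathcal A_1,\ldots,\mathcal A_m\subseteq\binom{[n]}k$ are
$s$-overlapping, then
\[
\sum_{i=1}^m|\mathcal A_i|\le
\max\left\{s\binom nk,\ m\binom{(s+1)k-1}k,\ m\,e(n,k,s)\right\}.
\]
\end{conj}

They proved it for $n\ge4k^2s$, and it also holds for $n\ge mk$
\cite{fr13,FW}. Replacing the sum by the minimum gives the rainbow
matching conjecture.

\begin{conj}[Aharoni--Howard \cite{AH}; Huang--Loh--Sudakov \cite{HLS}]
\label{rainbow}
If $n\ge(s+1)k$ and
$\mathcal F_1,\ldots,\mathcal F_{s+1}\subseteq\binom{[n]}k$ are
$s$-overlapping, then
\[
\min_i|\mathcal F_i|\le\max\left\{\binom{(s+1)k-1}k,\ e(n,k,s)\right\}.
\]
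\end{conj}

This was verified for $n>3k^2(s+1)$ in \cite{HLS}. Keevash, Lifshitz,
Long and Minzer \cite{KLLM} obtained $n\ge Csk$ with a large unspecified
constant $C$. For sufficiently large $s$, Kupavskii \cite{kup} obtained
$n>3\mathrm e(s+1)k$, and Lu, Wang and Yu \cite{LWY} obtained
$n\ge2(s+1)k$.

\subsection{Main results}

Our first result solves the sum problem in a range that is wider than
both ranges of Theorem~\ref{known}.

\begin{thm}\label{mth}
Let $k\ge3$, $m>s\ge1$, and
\begin{equation}\label{range}
n\ge(k-1)\left(\frac s{\ln2}+2\right)+s+1.
\end{equation}
If $\mathcal A_1,\ldots,\mathcal A_m\subseteq\binom{[n]}k$ are
$s$-overlapping, then
\[
\sum_{i=1}^m|\mathcal A_i|\le\max\left\{s\binom nk,\ m\,e(n,k,s)\right\}.
\]
Equality holds exactly in the following cases:
\begin{itemize}
\item[\textup{(i)}] $s$ of the families equal $\binom{[n]}k$, the others
are empty, and $s\binom nk\ge m\,e(n,k,s)$;
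\item[\textup{(ii)}] $\mathcal A_1=\cdots=\mathcal A_m=\mathcal E(S)$ for
an $s$-set $S$, and $s\binom nk\le m\,e(n,k,s)$.
\end{itemize}
\end{thm}

For many equal families, this is the Erd\H{o}s matching conjecture in the
range \eqref{range}. We state that case separately.

\begin{thm}\label{one}
Let $k\ge3$ and $s\ge1$, and assume \eqref{range}. If
$\mathcal F\subseteq\binom{[n]}k$ and $\nu(\mathcal F)\le s$, then
\[
|\mathcal F|\le\binom nk-\binom{n-s}k,
\]
with equality only if $\mathcal F=\mathcal E(S)$ for an $s$-set $S$.
\end{thm}

Here $1/\ln2=1.4426\ldots$, while the thresholds in Theorem~\ref{known}
equal $(k-1)(2s+1)+s+1$ and $\frac53(k-1)s+s$. The threshold
\eqref{range} is below the first for every $s\ge2$, and below the second
for every $s\ge12$.

The link between the last two theorems holds for all $n\ge(s+1)k$, and it
extends to nontrivial families. Let $h(n,k,s)$ be the largest size of a
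family $\mathcal F\subseteq\binom{[n]}k$ with
$\nu(\mathcal F)\le s<\tau(\mathcal F)$, and put
\[
m_0=\frac{s\binom nk}{e(n,k,s)}.
\]

\begin{thm}\label{transfer}
Let $k\ge2$, $m>s\ge1$ and $n\ge(s+1)k$. Let
$\mathcal A_1,\ldots,\mathcal A_m\subseteq\binom{[n]}k$ be
$s$-overlapping.
\begin{enumerate}
\item[\textup{(i)}] We have
$\sum_i|\mathcal A_i|\le\max\{m,m_0\}\ex(n,k,s)$.
\item[\textup{(ii)}] If $m\ge m_0+1$ and $\tau(\mathcal A_i)>s$ for every
$i$, then $\sum_i|\mathcal A_i|\le m\,h(n,k,s)$.
\end{enumerate}
\end{thm}

By (i), Conjecture~\ref{fw} holds for every $m$ whenever
$\ex(n,k,s)=e(n,k,s)$, and for $m\ge m_0$ it is equivalent to
Conjecture~\ref{emc}. The bound in (ii) is attained by $m$ equal
families. For $s=1$ it is the bound of \cite{zhang26} in the range
$m\ge n/k+1$. For results on $h(n,k,s)$ with $s\ge2$, see \cite{FK19}.

The method also applies to Conjecture~\ref{rainbow}.

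\begin{thm}\label{rth}
For every $\varepsilon>0$ there is $s_0(\varepsilon)$ with the following
property. Let $k,s\ge1$, and suppose that
\begin{enumerate}
\item[\textup{(i)}] $n\ge(2.1s+3)k$, or
\item[\textup{(ii)}] $s\ge s_0(\varepsilon)$ and
$n\ge(1/\ln2+\varepsilon)sk+s$.
\end{enumerate}
If $\mathcal F_1,\ldots,\mathcal F_{s+1}\subseteq\binom{[n]}k$ are
$s$-overlapping, then $\min_i|\mathcal F_i|\le e(n,k,s)$.
\end{thm}

We do not settle the three conjectures for smaller $n$, nor the
nontrivial sum problem for $s\ge2$ and $m<m_0+1$.

\subsection{Main ideas}

Choose distinct points $x_1,\ldots,x_s$ at random. From an
$s$-overlapping tuple we form a single family. A set is kept if it lies
in at least $s+1$ of the families, or if for some $j$ it contains $x_j$
and lies in at least $j$ of them. The merged family has matching number
at most $s$, so its expected size is at most $\ex(n,k,s)$. This gives a
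weighted bound for the tuple. For $s=1$, the averaging is of the kind
used in the no-homomorphism lemma \cite{AC} and in the work of Wang and
Zhang \cite{WZ} on cross-intersecting families.

In the other direction we use the scheme of Frankl \cite{fr13}. The
single-point sections of a shifted $k$-uniform family with $\nu\le s$
form an $s$-overlapping tuple of uniformity $k-1$. A shadow estimate then
reduces Conjecture~\ref{emc} to a weighted bound for this tuple. In
\cite{fr13,FK22} that bound is derived from random matchings. We derive
it instead from Conjecture~\ref{emc} for uniformity $k-1$, which gives
the best possible weight. The induction closes as long as $\mathcal E(S)$
contains at most about half of all sets. This is where $\ln2$ comes from.

For the rainbow problem, one choice of $x_1,\ldots,x_s$ must serve all
$s+1$ families. We obtain it by symmetry for general $s$, and by
concentration for large $s$.

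The numerical estimates are in Section~2, and the facts on shifted
families are in Section~3. Section~4 introduces merged families and
proves Theorem~\ref{transfer}. Theorems~\ref{one} and~\ref{mth} are
proved in Section~5, and Theorem~\ref{rth} in Section~6.

\section{Auxiliary inequalities}

Fix $s\ge1$. For $M\ge s+\ell$, write
\[
\varphi(M,\ell)=\frac{e(M,\ell,s)}{\binom M\ell}
=1-\prod_{i=0}^{\ell-1}\left(1+\frac s{M-s-i}\right)^{-1}.
\]
Thus $m_0=s/\varphi(n,k)$. The product formula gives
\begin{equation}\label{phi-exp}
1-\varphi(M,\ell)\ge\exp\left(-\frac{s\ell}{M-s-\ell+1}\right).
\end{equation}

We first describe when a random sequence of points enters a given set.

\begin{lem}\label{order}
Let $x_1,\ldots,x_s$ be a uniformly random sequence of distinct points of
a set $I$ with $|I|=M\ge s+\ell$. For an $\ell$-set $G$, let $\pi_G(j)$
be the probability that $x_j\in G$ and $x_1,\ldots,x_{j-1}\notin G$. Then
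\[
\pi_G(1)\ge\cdots\ge\pi_G(s),\qquad
\sum_{j=1}^s\pi_G(j)\le\varphi(M,\ell).
\]
If $G\subseteq I$, the sum equals $\varphi(M,\ell)$. If also $\ell\ge2$,
the sequence $\pi_G(j)$ is strictly decreasing.
\end{lem}

\begin{proof}
Let $u=|G\cap I|$; we may assume $u\ge1$. Then
$\pi_G(j)=\binom{M-j}{u-1}/\binom Mu$. The sum is the probability
$\varphi(M,u)$ that some $x_j$ lies in $G$, and this increases with $u$.
\end{proof}

The next estimate determines the range \eqref{range}.

\begin{lem}\label{ln2}
If $\ell\ge2$ and $N\ge\ell(s/\ln2+2)$, or if $\ell=1$ and
$N>(3s+1)/2$, then
\[
s\,\frac{1-\varphi(N,\ell)}{\varphi(N,\ell)}>\frac{(s+1)\ell}{\ell+1}.
\]
\end{lem}

\begin{proof}
For $\ell=1$ the left side is $N-s$, and the assertion is immediate. Let
$\ell\ge2$, and put
\[
R=\frac1{1-\varphi(N,\ell)},\qquad y=\frac{(s+1)\ell}{s(\ell+1)}.
\]
We must show that $R<1+1/y$.

Set $a=(s+\ell)/2$ and $D=N+\frac12-a$. Since $N\ge2s+2\ell$, we have
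$D>3a$. Convexity of the reciprocal gives
\[
\ln R=\sum_{i=0}^{\ell-1}\int_0^s\frac{du}{N-i-u}
\le\int_0^\ell\!\!\int_0^s\frac{du\,dv}{D-(u+v-a)}.
\]
On the rectangle of integration, $z=u+v-a$ is symmetrically distributed
and $|z|\le a$. We may therefore replace the integrand by $D/(D^2-z^2)$,
which is at most $1/(D-a/3)$. Hence
\begin{equation}\label{ln2-first}
\frac{s\ell}{\ln R}>N-\frac{4a}3
\ge\frac{s\ell}{\ln2}+\frac43\ell-\frac23s.
\end{equation}

The function
$f(y)=1/\ln(1+1/y)=\int_0^1y^u(y+1)^{1-u}\,du$ is concave, with
$f(1)=1/\ln2$ and $f'(1)=1/(2\ln^22)=1.04\ldots$. As
$y-1=(\ell-s)/(s(\ell+1))$, its tangent at $1$ gives
\[
s\ell f(y)\le\frac{s\ell}{\ln2}+\gamma(\ell-s),\qquad
\gamma=\frac{\ell f'(1)}{\ell+1}\in\left[\frac23,\frac43\right].
\]
Comparison with \eqref{ln2-first} shows that $\ln R<1/f(y)=\ln(1+1/y)$.
\end{proof}

A similar estimate is needed for Theorem~\ref{rth}(i).

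\begin{lem}\label{tail-ineq}
Let $k\ge2$ and $n\ge(2.1s+3)k$. Put $\ell=k-1$, $N=n-s-1$ and
$T=n-(s+1)k+1$. Then
\[
s\bigl(1-\varphi(N,\ell)\bigr)\ge(s+1)\varphi(T,\ell).
\]
\end{lem}

\begin{proof}
The hypothesis gives $N-s-\ell+1\ge(2.1s+2)\ell$ and
$T-s-\ell+1\ge(1.1s+1)\ell$. Put $y=s/(s+1)$ and $\theta=y/(1+0.1y)$. By
\eqref{phi-exp} and $\sinh z\le z\exp(z^2/6)$,
\[
1-\varphi(N,\ell)\ge\exp\left(-\frac y{2+0.1y}\right),\qquad
\varphi(T,\ell)\le1-\exp(-\theta)
\le\theta\exp\left(-\frac\theta2+\frac{\theta^2}{24}\right).
\]
Since $0<\theta<y<1$, it follows that
\begin{align*}
\ln\frac{y(1-\varphi(N,\ell))}{\varphi(T,\ell)}
&\ge\ln(1+0.1y)-\frac{0.1y^2}{(2+0.1y)(2+0.2y)}-\frac{\theta^2}{24}\\
&\ge\left(0.09-\frac1{40}-\frac1{24}\right)y>0.\qedhere
\end{align*}
\end{proof}

\section{Shifting, sections and shadows}

\subsection{Shifting}

For $i<j$, the shift $\sh_{ij}$ exchanges $j$ for $i$ in each member of a
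family that contains $j$ but not $i$, unless the new set is already a
member. Applied to all families of a tuple at once, it keeps their sizes
and keeps them $s$-overlapping; see \cite{F87,HLS}. In particular, it
does not increase $\nu$.

For $k$-sets $F=\{a_1<\cdots<a_k\}$ and $F'=\{a'_1<\cdots<a'_k\}$, write
$F'\le F$ if $a'_j\le a_j$ for all $j$. Finitely many shifts make each
family \emph{shifted}, which means that $F'\le F\in\mathcal F$ implies
$F'\in\mathcal F$. A shifted subfamily of a family survives every shift.

The following standard observation recovers equality cases after
shifting.

\begin{lem}\label{unshift}
Let $k\ge2$, $n>(s+1)k$ and $\nu(\mathcal F)\le s$. If
$\sh_{ij}(\mathcal F)=\mathcal E(S)$ for an $s$-set $S$, then
$\mathcal F=\mathcal E(S')$ for an $s$-set $S'$.
\end{lem}

\begin{proof}
If a set and its image under the transposition $(ij)$ both lie in
$\sh_{ij}(\mathcal F)$, then both lie in $\mathcal F$. Thus
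$\mathcal F=\mathcal E(S)$ unless $|S\cap\{i,j\}|=1$. In that case
$\mathcal F$ contains all sets meeting $S_0=S\setminus\{i,j\}$. The
members avoiding $S_0$ are intersecting, since two disjoint ones would
extend to a matching of size $s+1$. There are $\binom{n-s}{k-1}$ of them
on $n-s+1>2k$ points, and Theorem~\ref{ekr} completes the proof.
\end{proof}

We can also make shifted families symmetric on a final segment of $[n]$.

\begin{lem}\label{tail}
Let $K=(s+1)k\le n$, and let
$\mathcal F_1,\ldots,\mathcal F_{s+1}\subseteq\binom{[n]}k$ be shifted
and $s$-overlapping. Then there are shifted $s$-overlapping families
$\mathcal F_i'\supseteq\mathcal F_i$ in $\binom{[n]}k$ that are invariant
under all permutations of $[K,n]$.
\end{lem}

\begin{proof}
For $F=\{a_1<\cdots<a_k\}$, let
$F^*=\{\min(a_j,K-k+j):j\in[k]\}$, and put
$\mathcal F_i'=\{F:F^*\in\mathcal F_i\}$. The map $F\mapsto F^*$ is
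monotone, satisfies $F^*\le F$, and depends only on $F\cap[K-1]$. So
$\mathcal F_i'$ is shifted, contains $\mathcal F_i$, and has the required
invariance.

Suppose that $F_i\in\mathcal F_i'$, $i\in[s+1]$, are pairwise disjoint.
Map their union onto $[K]$ in increasing order. The image of $F_i$ is at
most $F_i^*$, so it lies in $\mathcal F_i$. The images form a rainbow
matching, a contradiction.
\end{proof}

\subsection{Sections and shadows}

Let $k\ge2$ and $n\ge(s+1)k$. For $\mathcal F\subseteq\binom{[n]}k$ and
$j\in[s+1]$, define
\begin{align*}
\mathcal F(\emptyset)&=\{F\in\mathcal F:F\cap[s+1]=\emptyset\},\\
\mathcal F(j)&=\{F\setminus\{j\}:F\in\mathcal F,\ F\cap[s+1]=\{j\}\}.
\end{align*}
These sections have ground set $[s+2,n]$. If $\mathcal F$ is shifted,
they are shifted and
$\mathcal F(1)\supseteq\cdots\supseteq\mathcal F(s+1)$. Put
\[
\sigma(\mathcal F)=\sum_{j=1}^s
\left(\binom{n-s-1}{k-1}-|\mathcal F(j)|\right),\qquad
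R_k=\{s+1,2(s+1),\ldots,k(s+1)\}.
\]
A shifted family containing $R_k$ contains every residue class of
$[(s+1)k]$ modulo $s+1$, so its matching number exceeds $s$.

The next lemma is Frankl's reduction \cite{fr13}, with the shadow
estimate sharpened as in \cite{FK22}. We include a proof.

\begin{lem}\label{shadow}
If $\mathcal F$ is shifted and $R_k\notin\mathcal F$, then
\[
|\mathcal F|\le e(n,k,s)-\sigma(\mathcal F)
+\frac{(s+1)(k-1)}k\,|\mathcal F(s+1)|.
\]
If moreover $\mathcal F(s+1)=\emptyset$, then
$\mathcal F\subseteq\mathcal E([s])$.
\end{lem}

\begin{proof}
At most $e(n,k,s)-\sigma(\mathcal F)$ members meet $[s]$, and exactly
$|\mathcal F(\emptyset)|+|\mathcal F(s+1)|$ avoid it. Both assertions
therefore follow from
\begin{equation}\label{shadow-bound}
|\mathcal F(\emptyset)|\le\left(s-\frac{s+1}k\right)|\mathcal F(s+1)|.
\end{equation}

Let $F=\{a_1<\cdots<a_k\}\in\mathcal F(\emptyset)$. Since $R_k\not\le F$,
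there is a largest $j$ with $a_j<j(s+1)$, and $j\ge2$. Let $F$ send
weight $1/j$ to each of the sets $F\setminus\{a_i\}$, $i\le j$. By
shiftedness they all belong to $\mathcal F(s+1)$.

Suppose that $G=\{b_1<\cdots<b_{k-1}\}$ receives weight from $F$. Then
$b_{j-1}<j(s+1)$, whereas $b_{i-1}=a_i\ge i(s+1)$ for $i>j$. Thus $G$
determines $j$. The deleted point lies in $[s+2,j(s+1)-1]\setminus G$,
which has $(j-1)s-1$ elements. So $G$ receives at most
\[
\frac{(j-1)s-1}j=s-\frac{s+1}j\le s-\frac{s+1}k.
\]
This proves \eqref{shadow-bound}.
\end{proof}

\section{Weighted bounds for overlapping families}

Let $\mathbf x=(x_1,\ldots,x_s)$ be a sequence of distinct points. The
\emph{rank} $r_{\mathbf x}(F)$ of a set $F$ is the least $j$ with
$x_j\in F$, and it is $s+1$ if there is no such $j$. For a nonnegative
integer function $w$ on the sets of a given size, define the
\emph{merged family}
\[
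\mathcal G(w,\mathbf x)=\{F:w(F)\ge r_{\mathbf x}(F)\}.
\]

\begin{lem}\label{rank}
Any $t\le s+1$ pairwise disjoint sets can be listed as $F_1,\ldots,F_t$
so that $r_{\mathbf x}(F_j)\ge j$ for every $j$.
\end{lem}

\begin{proof}
Two disjoint sets cannot have the same rank unless that rank is $s+1$.
List the sets in order of nondecreasing rank.
\end{proof}

For a tuple $\mathcal A_1,\ldots,\mathcal A_m\subseteq\binom{[n]}k$, put
\begin{equation}\label{notation}
w(F)=|\{i:F\in\mathcal A_i\}|,\qquad
\mathcal U=\{F:w(F)>s\},\qquad
W=\sum_{F\notin\mathcal U}w(F).
\end{equation}
Pairwise disjoint sets $F_1,\ldots,F_t$ with $w(F_j)\ge j$ form a rainbow
matching, because distinct families can be assigned to them greedily.

\begin{lem}\label{weighted}
Let $k\ge1$ and $n\ge(s+1)k$, and let
$\mathcal A_1,\ldots,\mathcal A_m\subseteq\binom{[n]}k$ be
$s$-overlapping. Then $\nu(\mathcal G(w,\mathbf x))\le s$ for every
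$\mathbf x$, and
\begin{equation}\label{weighted-bound}
|\mathcal U|+\frac{\varphi(n,k)}s\,W\le\ex(n,k,s).
\end{equation}
If $k\ge2$ and equality holds, then $w(F)\in\{0,s\}$ for all
$F\notin\mathcal U$, and $|\mathcal G(w,\mathbf x)|=\ex(n,k,s)$ for all
$\mathbf x$.
\end{lem}

\begin{proof}
By Lemma~\ref{rank}, $s+1$ pairwise disjoint members of
$\mathcal G(w,\mathbf x)$ could be listed with $w(F_j)\ge j$. They would
form a rainbow matching. This proves the first assertion.

Choose $\mathbf x$ uniformly at random in $[n]$. Members of $\mathcal U$
always lie in $\mathcal G(w,\mathbf x)$. By Lemma~\ref{order}, a set
$F\notin\mathcal U$ does so with probability
\begin{equation}\label{concave}
\sum_{j\le w(F)}\pi_F(j)\ge\frac{w(F)}s\,\varphi(n,k).
\end{equation}
For $k\ge2$ this inequality is strict when $0<w(F)<s$. Thus the left side
of \eqref{weighted-bound} is at most
$\mathbb E|\mathcal G(w,\mathbf x)|\le\ex(n,k,s)$, and the equality
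conditions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
Since $\varphi(n,k)/s=1/m_0$, Lemma~\ref{weighted} gives
\begin{equation}\label{chain}
\sum_{i=1}^m|\mathcal A_i|\le m|\mathcal U|+W
\le\max\{m,m_0\}\left(|\mathcal U|+\frac W{m_0}\right)
\le\max\{m,m_0\}\ex(n,k,s).
\end{equation}
This is (i).

For (ii), we first note that
\begin{equation}\label{hm-lower}
h(n,k,s)\ge e(n,k,s)-\binom{n-s-k}{k-1}+1.
\end{equation}
Indeed, take $L=[s+1,s+k]$, all $k$-sets meeting $[s-1]$, and all
$k$-sets that contain $s$ and meet $L$. This family has the stated size,
and it satisfies $\nu\le s<\tau$.

A merged family may have covering number at most $s$. To deal with this,
we hold one of the families in reserve. For $i\in[m]$, let $w_i(F)$ count
the indices $i'\ne i$ with $F\in\mathcal A_{i'}$, and put
\[
\mathcal H=\mathcal U\cup\mathcal G(w_i,\mathbf x)
\subseteq\mathcal G(w,\mathbf x).
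\]
We claim that $|\mathcal H|\le h(n,k,s)$. Since $\nu(\mathcal H)\le s$,
this is clear if $\tau(\mathcal H)>s$.

Otherwise $\mathcal H\subseteq\mathcal E(S)$ for an $s$-set $S$, and some
$A\in\mathcal A_i$ avoids $S$. Choose pairwise disjoint $(k-1)$-sets
$G_y\subseteq[n]\setminus(S\cup A)$, $y\in S$, uniformly at random.
Suppose that all $s$ sets $G_y\cup\{y\}$ lie in $\mathcal H$. As
$w_i\ge s$ on $\mathcal U$, Lemma~\ref{rank} lists them as
$F_1,\ldots,F_s$ with $w_i(F_j)\ge j$. They form a rainbow matching that
does not use $\mathcal A_i$, and $A$ extends it, a contradiction. So one
of these sets is always missing from $\mathcal H$. Taking expectations
gives $|\mathcal E(S)\setminus\mathcal H|\ge\binom{n-s-k}{k-1}$, and the
claim follows from \eqref{hm-lower}.

Now choose $i$ and $\mathbf x$ uniformly and independently. The mean of
$w_i(F)$ is $\frac{m-1}mw(F)$. Applying \eqref{concave} to $w_i$, and
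using $m-1\ge m_0$, we obtain
\[
h(n,k,s)\ge\mathbb E|\mathcal H|
\ge|\mathcal U|+\frac{m-1}{m\,m_0}\,W
\ge|\mathcal U|+\frac Wm\ge\frac1m\sum_{i=1}^m|\mathcal A_i|.\qedhere
\]
\end{proof}

\section{Families with bounded matching number}

\subsection{The one-family bound}

We combine Lemma~\ref{shadow} in uniformity $k$ with
Lemma~\ref{weighted} in uniformity $k-1$.

\begin{proof}[Proof of Theorem~\ref{one}]
Fix $s$. Call $(n,k)$ \emph{admissible} if $k=1$ and $n>s$, or $k=2$ and
$n>(5s+3)/2$, or $k\ge3$ and \eqref{range} holds. Admissible pairs
satisfy $n\ge(s+1)k$. If $(n,k)$ is admissible and $k\ge2$, then
$(N,\ell)=(n-s-1,k-1)$ is admissible and satisfies the hypothesis of
Lemma~\ref{ln2}. We prove by induction on $k$ that $\ex(n,k,s)=e(n,k,s)$
for all admissible pairs. For $k=1$ both sides equal $s$.

Let $k\ge2$, and let $\mathcal F$ be shifted, with $\nu(\mathcal F)\le s$
and $|\mathcal F|\ge e(n,k,s)$. Write $\sigma=\sigma(\mathcal F)$ and
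$\varphi=\varphi(N,\ell)$. The sections
$\mathcal F(1),\ldots,\mathcal F(s+1)$ are $s$-overlapping, since
pairwise disjoint sets $G_j\in\mathcal F(j)$ would give the matching
$\{G_j\cup\{j\}:j\in[s+1]\}$ in $\mathcal F$. They are nested, so in the
notation \eqref{notation}
\[
\mathcal U=\mathcal F(s+1),\qquad W=s\binom N\ell-\sigma-s|\mathcal U|.
\]
By the induction hypothesis, $\ex(N,\ell,s)=\varphi\binom N\ell$.
Lemma~\ref{weighted} therefore reads
\[
\sigma\ge s\,\frac{1-\varphi}\varphi\,|\mathcal U|.
\]
On the other hand $R_k\notin\mathcal F$, and Lemma~\ref{shadow} gives
\[
\sigma\le\frac{(s+1)\ell}{\ell+1}\,|\mathcal U|.
\]
By Lemma~\ref{ln2}, these two inequalities force $\mathcal U=\emptyset$.
Hence $\mathcal F\subseteq\mathcal E([s])$, and so
$\mathcal F=\mathcal E([s])$. As every family can be shifted, the
induction is complete.

Finally, for $k\ge3$ every extremal family is carried to
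$\mathcal E([s])$ by a sequence of shifts. Lemma~\ref{unshift} undoes
them one at a time.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{mth}]
We have $\ex(n,k,s)=e(n,k,s)$ and $m_0\,e(n,k,s)=s\binom nk$, so the
bound is Theorem~\ref{transfer}(i). The tuples in (i) and (ii) attain it.

Suppose that equality holds, and use the notation \eqref{notation}. Then
\eqref{chain} is tight throughout. Thus $w=m$ on $\mathcal U$, and
Lemma~\ref{weighted} gives $w\in\{0,s\}$ elsewhere. By the same lemma and
Theorem~\ref{one}, every merged family $\mathcal G(w,\mathbf x)$ has the
form $\mathcal E(S)$.

First let $\mathcal U=\emptyset$. Then $W=s\binom nk$, so each $k$-set
lies in exactly $s$ families. By Hall's theorem, $s+1$ pairwise disjoint
sets form a rainbow matching unless they all lie in the same $s$
families. Any two disjoint sets extend to $s+1$ pairwise disjoint sets,
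and the disjointness graph on $\binom{[n]}k$ is connected because $n>2k$.
Hence all $k$-sets lie in the same $s$ families, which is case (i).

Now let $\mathcal U\ne\emptyset$. Choose $X=\{x_1,\ldots,x_s\}$ disjoint
from a member of $\mathcal U$, and write
$\mathcal G(w,\mathbf x)=\mathcal E(S)$. That member meets $S$, so there
is a point $y\in S\setminus X$. Every set meeting $S$ has $w\ge s$, and
it has $w\ge s+1$ if it also avoids $X$.

Suppose that a set $F$ with $w(F)\ge1$ avoids $S$. Since \eqref{range}
gives $n\ge2k+2s-1$, some $k$-set contains $y$ and avoids
$X\cup F\cup(S\setminus\{y\})$. Extend these two sets to a matching of
size $s+1$ by sets through the other points of $S$. The values of $w$ on
this matching are at least $1,s,\ldots,s,s+1$, so it is a rainbow
matching, a contradiction.

Consequently every merged family is contained in $\mathcal E(S)$, and so
equals it. Given $F\in\mathcal E(S)$, we may choose the sequence
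$\mathbf x$ outside $F$, and this shows that $F\in\mathcal U$. Thus
$w=m$ on $\mathcal E(S)$ and $w=0$ elsewhere, which is case (ii).
\end{proof}

\section{Rainbow matchings}

Here we merge the sections of each of the $s+1$ families separately,
using one sequence $\mathbf x$ for all of them. Let $k\ge2$,
$\ell=k-1$ and $N=n-s-1$, and identify $[s+2,n]$ with $[N]$ in increasing
order. For a shifted family $\mathcal F\subseteq\binom{[n]}k$, put
\[
w_{\mathcal F}(G)=|\{j\in[s+1]:G\in\mathcal F(j)\}|,\qquad
\mathcal F^{\mathbf x}=\mathcal G(w_{\mathcal F},\mathbf x)
\subseteq\binom{[N]}\ell.
\]
The sections are nested, so $G\in\mathcal F(j)$ if and only if
$w_{\mathcal F}(G)\ge j$.

\begin{lem}\label{common}
Let $k\ge2$, and assume \textup{(i)} or \textup{(ii)} of
Theorem~\ref{rth}, with $s_0(\varepsilon)$ sufficiently large. Consider
at most $s+1$ shifted families $\mathcal F\subseteq\binom{[n]}k$, each
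with $|\mathcal F|>e(n,k,s)$ and $R_k\notin\mathcal F$. In case
\textup{(i)}, assume that they are invariant under permutations of
$[(s+1)k,n]$. Then there is one sequence $\mathbf x$ such that
$|\mathcal F^{\mathbf x}|>e(N,\ell,s)$ for all of them.
\end{lem}

\begin{proof}
For one of the families $\mathcal F$, write
\[
\mathcal B=\mathcal F(s+1),\qquad
\mathcal M_j=\binom{[N]}\ell\setminus\mathcal F(j),\qquad
\sigma=\sigma(\mathcal F)=\sum_{j=1}^s|\mathcal M_j|.
\]
Then $\mathcal M_1\subseteq\cdots\subseteq\mathcal M_s$, and each
$\mathcal M_j$ is closed under moving points to the right.
Lemma~\ref{shadow} gives
\begin{equation}\label{sigma-small}
\sigma<(s+1)|\mathcal B|.
\end{equation}
Sorting the $\ell$-sets by rank, we find
$|\mathcal F^{\mathbf x}|=e(N,\ell,s)+P-Q$, where
\[
P=|\{G\in\mathcal B:r_{\mathbf x}(G)=s+1\}|,\qquad
Q=\sum_{j=1}^s|\{G\in\mathcal M_j:r_{\mathbf x}(G)=j\}|.
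\]
We need $P>Q$ for all the families at once.

\medskip
\noindent\textit{Case \textup{(i)}.}
Let $\mathbf x$ consist of the last $s$ points of $[N]$. Since
$\mathcal B$ is shifted, no $s$-set is avoided by more of its members.
Averaging over all $s$-sets gives
$P\ge(1-\varphi(N,\ell))|\mathcal B|$.

Let $I$ consist of the last $T=n-(s+1)k+1$ points of $[N]$. By
invariance, $Q$ takes the same value for every sequence in $I$, so it
equals its mean over a random such sequence. For each $G$, the indices
$j$ with $G\in\mathcal M_j$ form a final segment of $[s]$.
Lemma~\ref{order} therefore yields
\[
Q=\sum_G\ \sum_{j:\,G\in\mathcal M_j}\pi_G(j)
\le\frac{\varphi(T,\ell)}s\,\sigma.
\]
Now \eqref{sigma-small} and Lemma~\ref{tail-ineq} give $Q<P$.

\medskip
\noindent\textit{Case \textup{(ii)}.}
Define $\eta>0$ by
$\exp\bigl(-1/(1/\ln2+\varepsilon/2)\bigr)=\frac12+2\eta$. Take
$\delta>0$ small in terms of $\varepsilon$, and then $s$ large in terms
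of $\delta$. Put
\[
b=\lceil\delta N\rceil,\qquad t=\lceil\delta^2s\rceil,\qquad
I=[b+t+1,N-b],\qquad M=|I|.
\]
Since $N\ge(1/\ln2+\varepsilon)s(\ell+1)-1$ and $M\ge(1-3\delta)N$, we
have $M-s-\ell+1\ge(1/\ln2+\varepsilon/2)s\ell$. By \eqref{phi-exp},
\begin{equation}\label{phi-half}
\varphi(M,\ell)\le\tfrac12-2\eta.
\end{equation}
Let $x_{s-t+1},\ldots,x_s$ be the points of $[b+1,b+t]$, and let
$x_1,\ldots,x_{s-t}$ be a uniformly random sequence of distinct points of
$I$.

Put $\rho=\ell/b\le1/(\delta s)$. Degrees in $\mathcal B$ are
nonincreasing along $[N]$, and degrees in $\mathcal M_j$ are
nondecreasing. Comparison with the first or the last $b$ points shows
that a point of $[b+1,N-b]$ lies in at most $\rho|\mathcal B|$ members of
$\mathcal B$, and in at most $\rho|\mathcal M_j|$ members of
$\mathcal M_j$. Repeating the comparison among the members through one
point shows that two such points lie together in at most
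$\rho^2|\mathcal M_j|$ members of $\mathcal M_j$.

We first estimate the means. The $t$ fixed points meet at most
$t\rho|\mathcal B|\le2\delta|\mathcal B|$ members of $\mathcal B$. So
\eqref{phi-half} gives
\begin{equation}\label{mean-P}
\mathbb EP\ge\bigl(1-\varphi(M,\ell)-2\delta\bigr)|\mathcal B|
\ge\left(\tfrac12+\eta\right)|\mathcal B|.
\end{equation}
For $j\le s-t$, the $j$th term of $Q$ has mean
$\sum_{G\in\mathcal M_j}\pi_G(j)$. For $j>s-t$, choose a further random
point $y\in I\setminus\{x_1,\ldots,x_{s-t}\}$. Since $x_j<y$, the $j$th
term is at most the number of members of $\mathcal M_j$ that contain $y$
and avoid $x_1,\ldots,x_{s-t}$. Its mean is thus at most
$\sum_{G\in\mathcal M_j}\pi_G(s-t+1)$. By Lemma~\ref{order}, the sequence
$\pi_G(\min\{j,s-t+1\})$, $j\in[s]$, is nonincreasing, and its average is
at most $\varphi(M,\ell)/(s-t+1)$. The same bound holds for its average
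over any final segment. Hence
\begin{equation}\label{mean-Q}
\mathbb EQ\le\frac{\varphi(M,\ell)}{s-t+1}\,\sigma
\le\left(\tfrac12-\eta\right)\frac\sigma{s+1}
\le\left(\tfrac12-\eta\right)|\mathcal B|.
\end{equation}

Now replace one random entry $x_i$ by an unused point of $I$. This
changes $P$ by at most $\rho|\mathcal B|$. It changes the $i$th term of
$Q$ by at most $\rho|\mathcal M_i|$, and $|\mathcal M_i|\le\sigma/t$
because $i\le s-t$. For $j\ne i$, it changes the $j$th term by at most
$\rho^2|\mathcal M_j|$. By \eqref{sigma-small}, both $P$ and $Q$ change
by at most
\[
c=\frac{4|\mathcal B|}{\delta^3s}.
\]
Exchanging two random entries amounts to three replacements. So the
martingales obtained by exposing $x_1,\ldots,x_{s-t}$ in turn have
differences at most $3c$. By Azuma's inequality, each of $P$ and $Q$
deviates from its mean by $\eta|\mathcal B|$ or more with probability at
most $2\exp(-\eta^2\delta^6s/288)$. For large $s$ this is less than
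$1/(2s+2)$. Thus some $\mathbf x$ avoids all these deviations for all the
families. For this sequence, \eqref{mean-P} and \eqref{mean-Q} give
$P>|\mathcal B|/2>Q$.
\end{proof}

Lemma~\ref{common} does not cover families that contain $R_k$. We carry
them through the induction by strengthening the statement.

\begin{proof}[Proof of Theorem~\ref{rth}]
Call a shifted family $\mathcal F\subseteq\binom{[n]}k$ \emph{rich} if
$|\mathcal F|>e(n,k,s)$ or $R_k\in\mathcal F$. By shifting, it suffices
to show that rich families $\mathcal F_1,\ldots,\mathcal F_{s+1}$ are not
$s$-overlapping. We use induction on $k$. Each of the hypotheses (i) and
(ii) implies $n\ge(s+1)k$ and passes from $(n,k)$ to $(n-s-1,k-1)$. For
$k=1$, every rich family contains $\{1\},\ldots,\{s+1\}$, and the
assertion holds.

Let $k\ge2$, and suppose that the families are $s$-overlapping. In case
(i), Lemma~\ref{tail} lets us assume that they are invariant under
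permutations of $[(s+1)k,n]$. Apply Lemma~\ref{common} to those that do
not contain $R_k$, and let $\mathbf x$ be the resulting sequence. For
these families, $|\mathcal F_i^{\mathbf x}|>e(N,\ell,s)$. For the others,
$\mathcal F_i^{\mathbf x}$ contains the shifted family
$\mathcal F_i(s+1)$, which contains $R_{k-1}$ under our identification.

Simultaneous shifting therefore turns
$\mathcal F_1^{\mathbf x},\ldots,\mathcal F_{s+1}^{\mathbf x}$ into rich
families. By induction the shifted families are not $s$-overlapping, so
neither are the $\mathcal F_i^{\mathbf x}$. Choose pairwise disjoint sets
$G_i\in\mathcal F_i^{\mathbf x}$. By Lemma~\ref{rank}, there is a
permutation $j_1,\ldots,j_{s+1}$ of $[s+1]$ with
\[
w_{\mathcal F_i}(G_i)\ge r_{\mathbf x}(G_i)\ge j_i.
\]
Thus $G_i\in\mathcal F_i(j_i)$. Regarding $G_i$ again as a subset of
$[s+2,n]$, we obtain pairwise disjoint sets
$G_i\cup\{j_i\}\in\mathcal F_i$. This contradiction completes the proof.
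\end{proof}

\end{document}
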